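\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{The torus cannot be recognized among closed aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 5$, we show that no algorithm decides whether a closed
aspherical $n$-manifold is homeomorphic to the torus. The same holds for
every nilmanifold of dimension at least five. The proof reverses the
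plus-construction inside the class of aspherical manifolds, with a kernel
that vanishes exactly when a given word is trivial. We also obtain an
Adian--Rabin theorem for closed aspherical manifolds, and aspherical
manifolds that the homology of finite covers cannot distinguish from tori.
\end{abstract}

\section{Introduction}

The purpose of this paper is to settle, in dimensions at least five, the
following recognition problem. \emph{Given a triangulated closed manifold
which is known to be aspherical, can one decide whether it is a torus?} We
begin by recalling the earlier work on recognition problems and on
constructions of aspherical spaces.

Adian and Rabin \cite{Ad,Ra} show that the triviality of a finitely
presented group is undecidable. From a word $w$ they build a group which
collapses if $w=1$, and which is an iterated amalgam otherwise. Markov
deduces that the homeomorphism problem is unsolvable in dimensions at least
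four. Novikov uses homology spheres to show that $S^n$ cannot be recognized
for $n\geq5$, and the same then follows for every closed $n$-manifold by
taking connected sums (see \cite{CL,FHK}). This says nothing about
aspherical inputs, since the connected sum of a torus with a non-simply
connected homology sphere is never aspherical.

Some undecidability results are known for aspherical spaces. Collins and
Miller \cite{CM} construct a finite aspherical presentation of a group with
unsolvable word problem. The reflection group trick embeds this group in the
fundamental group of a closed aspherical manifold \cite[Chapter 11]{Da}.
Zimmermann \cite{Zi} finds unsolvable isomorphism problems among the groups
of higher-dimensional Seifert fibre spaces. Very recently, the
contractibility of finite $2$-complexes was shown to be undecidable
\cite{bal}. In the other direction, $\Z^n$ can be recognized in any class of
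presentations with uniformly solvable word problem \cite{GMW}. To defeat
every algorithm one therefore needs aspherical manifolds which contain a
complicated group, and which collapse all the way to a torus when a single
word is trivial. To our knowledge, no such family was known.

The difficulty lies in the homology. The hyperbolization procedures of
Gromov \cite{Gr} and Davis--Januszkiewicz \cite{DJ}, and their relative
versions \cite{DJW}, produce aspherical manifolds but create new homology.
The theorem of Kan and Thurston \cite{KT} reverses Quillen's
plus-construction. It produces aspherical spaces with the original homology,
but these are not manifolds. As Leary \cite{Le} points out, the $2$-sphere
shows that no general procedure has both virtues.

We use one extra circle to remove the homology created by hyperbolization.
Our hyperbolized manifold carries a homeomorphism, assembled from
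monodromies of torus knots, whose mapping torus has no new homology.
Moreover, the new part of the fundamental group dies together with the
circle. Following the pattern of Adian and Rabin, we arrange that the circle
dies together with $w$.

\textit{Notation.} A manifold is given to an algorithm by a combinatorial
triangulation. Aspherical spaces are connected, and a presentation is
aspherical if its $2$-complex is. The normal closure of a group element $x$
is written $\ncl{x}$.

\begin{theorem}\label{main}
Let $N$ be the total space of a smooth fibre bundle over a closed orientable
aspherical $3$-manifold, whose fibre is a closed aspherical manifold of
dimension at least two. Let $H$ be a group given by a finite aspherical
presentation. There is an algorithm which turns each word $w$ in the
generators of $H$ into a closed PL manifold $N_w$ of the same dimension as
$N$. There are a map $f_w:N_w\to N$ and a homomorphism
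$\iota:H\to\pi_1(N_w)$ such that:
\begin{enumerate}
\item[(i)] $f_w$ induces an isomorphism on cohomology for every local
coefficient system on $N$, and induces a surjection of fundamental groups
with kernel $\ncl{\iota(w)}$;
\item[(ii)] if $w=1$ in $H$, then $f_w$ is a homotopy equivalence;
\item[(iii)] if $w\neq1$ in $H$, then $N_w$ is aspherical and $\iota$ is
injective.
\end{enumerate}
\end{theorem}

Thus $N_w$ is aspherical for every $w$, and by (i) its plus-construction
with respect to $\ncl{\iota(w)}$ is $N$. For $n\geq5$ we draw the following
conclusions.

\begin{enumerate}
\item[(1)] \textbf{$H$ has unsolvable word problem.}
\begin{itemize}
\item Neither $T^n$ nor any other $n$-dimensional nilmanifold can be
recognized among closed aspherical $n$-manifolds (Corollary \ref{torus}).
\item It is undecidable whether such a manifold is homeomorphic to a flat
one, or to a nonpositively curved one (Corollary \ref{curv}).
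\item It is undecidable whether its fundamental group is abelian, amenable,
linear or residually finite (Corollary \ref{markov}).
\end{itemize}
\item[(2)] \textbf{$H$ is not residually finite.}
\begin{itemize}
\item A closed aspherical $n$-manifold need not be a torus even if its group
has the profinite completion of $\Z^n$ and all its finite covers are
homology tori (Corollary \ref{prof}).
\end{itemize}
\end{enumerate}

Section 2 describes the hyperbolization and its mapping torus. Section 3
contains the proof of Theorem \ref{main}, and Section 4 gives the
applications.

\section{Hyperbolization with a monodromy}

In this section we construct a hyperbolized simplex with a
self-homeomorphism, and substitute it into a triangulated manifold. The
substitution follows \cite{DJ}, and the treatment of a cone point follows
\cite{DJW}.

\begin{definition}\label{corner}
Let $X$ be a finite cube complex with a family of subcomplexes $F_i$. For a
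vertex $z$ put $I(z)=\{i: z\in F_i\}$. We call $X$ a \emph{flag
$m$-manifold with facets} $F_i$ if, for every vertex $z$,
\[
\lk(z,X)=S_z*\sigma_z,\qquad
\lk(z,F_i)=S_z*(\sigma_z-i)\quad (i\in I(z)).
\]
Here $\sigma_z$ is a simplex with vertex set $I(z)$, the face opposite to
$i$ is $\sigma_z-i$, and $S_z$ is a flag PL sphere of dimension
$m-1-|I(z)|$, possibly empty.
\end{definition}

A product of two such complexes is again one. So is each facet, whose own
facets are its intersections with the other facets.

Choose distinct primes $p_2,q_2,p_3,q_3,\ldots$. For $j\geq2$, let
$\Sigma_j$ be the fibre surface of the $(p_j,q_j)$ torus knot. It is
orientable, of positive genus, and has one boundary circle. Let
$\Sigma_j^\circ$ be the complement of an open collar of the boundary. We
represent the monodromy by a PL homeomorphism $\varphi_j$ which is the
identity on the closure of this collar. The mapping torus of $\varphi_j$ is
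the knot exterior, and a point of the closed collar traces out a meridian.

\begin{lemma}\label{knots}
Let $J\subset\{2,3,\ldots\}$ be finite, and let $E_J$ be the mapping torus of
$\prod_{j\in J}\varphi_j$ on $\prod_{j\in J}\Sigma_j^\circ$. Then
$E_J\to S^1$ is an isomorphism on integral homology. For
$x\in\prod_{j\in J}\partial\Sigma_j^\circ$, the loop $\{x\}\times S^1$
normally generates $\pi_1(E_J)$.
\end{lemma}

\begin{proof}
The first claim is the computation familiar from Brieskorn spheres
\cite{Mi}. The reduced homology of $\prod_{j\in J}\Sigma_j^\circ$ is the sum
of the free abelian groups $\bigotimes_{j\in J'}H_1(\Sigma_j)$ over nonempty
$J'\subset J$. The Alexander polynomial of the $j$-th knot is the cyclotomic
polynomial $\Phi_{p_jq_j}$. Hence every eigenvalue $\zeta$ of the monodromy
on the summand for $J'$ is a root of unity of order
$\prod_{j\in J'}p_jq_j$. This order is not a prime power, so $\zeta-1$ is an
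algebraic unit. The monodromy minus the identity therefore has determinant
$\pm1$ on reduced homology, and the Wang sequence proves the claim.

Killing the loop $\{x\}\times S^1$ gives the quotient of
$\prod_{j\in J}\pi_1(\Sigma_j^\circ)$ by the relations $y=\varphi_{j*}(y)$.
The quotient of each factor is a knot group modulo its meridian, which is
trivial.
\end{proof}

We make $\Sigma_j$ into a flag $2$-manifold with three facets $a_j,b_j,c_j$.
Divide a triangle into three squares around its centre, and subdivide these
into fine square grids. Choose $2\operatorname{genus}(\Sigma_j)$ interior
edges, far from each other, one of which ends at the centre. Cut along them
and reglue the slits crosswise in pairs, respecting the orientation. Each
pair adds a handle, and all interior links are now cycles of length $4$, $7$
or $8$. The facets are the three sides of the triangle. The map $\varphi_j$
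is not required to preserve the squares.

Put $\Sigma_1=[0,1]$, $b_1=\{0\}$ and $c_1=\{1\}$. Define a subcomplex of
$\Sigma_1\times\cdots\times\Sigma_m$ by
\begin{equation}\label{defX}
X^m=\{(z_1,\ldots,z_m): z_{j-1}\in c_{j-1}\text{ or }z_j\in a_j,
\text{ for each }2\leq j\leq m\}.
\end{equation}
Its facets are $F_i=\{z\in X^m: z_{i+1}\in b_{i+1}\}$ for $0\leq i<m$, and
$F_m=\{z\in X^m:z_m\in c_m\}$. Define $\bar X^m$ and $\bar F_i$ by the same
formulas, with an ordinary triangle $T_j$ in place of $\Sigma_j$ for each
$j\geq2$. Let $x_0,\ldots,x_m$ be the barycentric coordinates on the simplex
$\Delta^m$.

\begin{lemma}\label{simplex}
The complex $X^m$ is a flag $m$-manifold with facets $F_0,\ldots,F_m$. There
is a PL homeomorphism $\bar X^m\cong\Delta^m$ taking each $\bar F_i$ onto
$\{x_i=0\}$.
\end{lemma}

\begin{proof}
Both statements are clear for $m=1$. For $m\geq2$, let $F$ be the last facet
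of $X^{m-1}$. Formula (\ref{defX}) says that
\[
X^m=(X^{m-1}\times a_m)\cup_{F\times a_m}(F\times\Sigma_m).
\]
By induction the two pieces are flag $m$-manifolds, and $F\times a_m$ is a
facet of both. Their remaining facets are joined in pairs to form
$F_0,\ldots,F_m$. At a vertex $z\in F\times a_m$, the link in either piece
is the cone on $\lk(z,F\times a_m)$. Hence the link in $X^m$ is the
suspension of $\lk(z,F\times a_m)$, and likewise for each $F_i$ containing
$z$. A suspension of a flag PL sphere is a flag PL sphere, so Definition
\ref{corner} holds at $z$. At the other vertices it holds by induction.

In the same way, $\bar X^m$ is the union of $\Delta^{m-1}\times[0,1]$ and
$\Delta^{m-2}\times\Delta^2$ along $\Delta^{m-2}\times[0,1]$. The hyperplane
$x_{m-1}+x_m=1/2$ cuts $\Delta^m$ into two polytopes of exactly these
combinatorial types. In this identification $a_m$, $b_m$ and $c_m$ correspond
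to the cutting hyperplane, to $x_{m-1}=0$ and to $x_m=0$. The induced
isomorphism of barycentric subdivisions is the required homeomorphism.
\end{proof}

Let $\rho_j:\Sigma_j\to T_j$ collapse $\Sigma_j^\circ$ to an interior point
$o_j$ and map the collar homeomorphically onto $T_j-\{o_j\}$. Choose it to
respect the sides and to be PL near the boundary. The products of the
$\rho_j$ and of the $\varphi_j$, with the identity on $\Sigma_1$, restrict to
maps
\[
\rho:X^m\to\bar X^m=\Delta^m,\qquad \varphi:X^m\to X^m .
\]
We have $\rho\varphi=\rho$ and $\rho^{-1}\{x_i=0\}=F_i$. The conditions in
(\ref{defX}) involve only the boundaries of the surfaces. Hence the fibre of
$\rho$ over $\bar z$ is $\prod_{j\in J}\Sigma_j^\circ$, where
$J=\{j:\bar z_j=o_j\}$. The points with $J\neq\emptyset$ form a subpolyhedron
$D_0\subset\Delta^m$ of dimension at most $m-2$. A vertex of $\Delta^m$ is a
vertex of $[0,1]\times T_2\times\cdots\times T_m$, so $\rho$ is a PL
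homeomorphism over a neighbourhood of it.

\begin{proposition}\label{hyp}
Let $M$ be a compact connected PL $m$-manifold, $m\geq2$. Let $A\subsetneq M$
be a nonempty compact connected PL submanifold of codimension zero containing
a neighbourhood of $\partial M$. One can construct a compact connected PL
$m$-manifold $\widehat M\supset A$ with boundary $\partial M$, a PL
homeomorphism $h$ of $\widehat M$, and a map $q:\widehat M\to M$. The maps
$h$ and $q$ are the identity on $A$, and $qh=q$. There is a compact
subpolyhedron $D\subset M-A$ of dimension at most $m-2$ such that:
\begin{enumerate}
\item[(a)] $q$ is a homeomorphism over $M-D$.
\item[(b)] The fibre over a point of $D$ is a product
$\prod_{j\in J}\Sigma_j^\circ$ on which $h$ acts by
$\prod_{j\in J}\varphi_j$. Each point of
$\prod_{j\in J}\partial\Sigma_j^\circ$ is joined to $q^{-1}(M-D)$ by a path
of fixed points of $h$.
\item[(c)] If $A$ is aspherical, then $\widehat M$ is aspherical and
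$\pi_1(A)\to\pi_1(\widehat M)$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $B=\partial A-\partial M$. Triangulate $M-\Int A$, where the interior is
taken in $M$, and attach the cone on $B$ with apex $v$. Let $K$ be the
barycentric subdivision of the result. It is a connected flag complex, and
the link of every simplex other than $v$ is a PL sphere. Let
$d:K\to\Delta^m$ be the simplicial map sending the barycentre of each
$i$-simplex to the $i$-th vertex. Define
\[
\widehat K=\{(y,z)\in K\times X^m: d(y)=\rho(z)\},
\]
with $q(y,z)=y$ and $h(y,z)=(y,\varphi(z))$.

Over a simplex $\tau$ of $K$ lies a copy of $\rho^{-1}(d\tau)$, which is
$X^m$ or an intersection of facets. Thus $\widehat K$ is a finite cube
complex and $h$ is a PL homeomorphism. The complex is connected because $K$
and the fibres of $q$ are. Suppose that $(y,z)$ is a vertex and that $y$ lies
in the interior of $\tau$. Then $I(z)$ is the complement of the vertex set of
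$d\tau$, and Lemma \ref{simplex} gives
\[
\lk((y,z),\widehat K)=S_z*\lk(\tau,K).
\]
All these links are flag. They are PL $(m-1)$-spheres, except possibly at the
unique point $\hat v$ over $v$.

Shrink the star of $v$ linearly towards $v$ to a cone $C$, so small that $q$
is a PL homeomorphism over a neighbourhood of $C$. The manifold $K-\Int C$ is
$M-\Int A$ with a collar added along $B$. We may therefore identify $M$ with
$(K-\Int C)\cup_B A$, and define
\[
\widehat M=q^{-1}(K-\Int C)\cup_B A .
\]
Extend $q$ and $h$ by the identity on $A$, and put $D=d^{-1}(D_0)$. The
description of the fibres of $\rho$ gives (a) and the first part of (b). In
particular, $\widehat M$ is connected. For the second part of (b), move each
coordinate $z_j$ with $j\in J$ slightly into the open collar of $\Sigma_j$.
This path stays over the same open simplex of $K$ and is fixed by $h$.

It remains to prove (c). By uniqueness of regular neighbourhoods,
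$\widehat M$ is homeomorphic to the space obtained by cutting off the corners
of the cubes of $\widehat K$ at $\hat v$, and gluing $A$ along $B$ to the
union of the cut faces. Let $Q$ be the universal cover of $\widehat K$, and
call the lifts of $\hat v$ \emph{marked}. Performing the same replacement at
each marked vertex $u$, with a copy $A_u$ of $A$, gives a covering space $Z$
of $\widehat M$.

By Gromov's link condition, $Q$ is a CAT(0) cube complex. Fix a marked vertex
$u_0$. The edge distance from $u_0$ to a vertex is the number of hyperplanes
separating the two, and the edges at that vertex which lead closer to $u_0$
span a cube \cite{Sa,NR}. List the vertices $u_0,u_1,\ldots$ by nondecreasing
distance from $u_0$. Let $Q_i$ be the union of the cubes whose vertices all
lie in $\{u_0,\ldots,u_i\}$. For $i\geq1$, let $C_i$ be the cube spanned by
the edges at $u_i$ leading closer to $u_0$. Then $Q_i=Q_{i-1}\cup C_i$, and
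$Q_{i-1}\cap C_i$ is the union of the faces of $C_i$ not containing $u_i$.
This union is contractible.

Let $Z_i\subset Z$ consist of the truncated cubes of $Q_i$ and the copies
$A_u$ for marked $u\in Q_i$. Write $C_i'$ for the truncation of $C_i$. The
intersection $C_i'\cap Z_{i-1}$ contains the cut faces of $C_i'$ at the
marked vertices other than $u_i$. These are disjoint simplices, and
collapsing each to a point turns the intersection into $Q_{i-1}\cap C_i$. So
the intersection is contractible, and $Z_{i-1}\cup C_i'$ deformation retracts
to $Z_{i-1}$.

If $u_i$ is unmarked, this union is $Z_i$. Otherwise $Z_i$ is obtained from
it by attaching $A_{u_i}$ along one simplex, so that
$Z_i\simeq Z_{i-1}\vee A$. Since $Z_0=A$, every $Z_i$ is aspherical and every
inclusion $Z_{i-1}\subset Z_i$ is injective on $\pi_1$. Hence $Z=\bigcup Z_i$
is aspherical and $\pi_1(A)\to\pi_1(Z)$ is injective. This proves (c).
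\end{proof}

Let $E$ be the mapping torus of $h$. It contains $A\times S^1$, and its
boundary is $\partial M\times S^1$. The map $q$ induces a map
$g:E\to M\times S^1$, which is the identity on $A\times S^1$. Let
$\beta:M\times S^1\to M$ be the projection and put $\alpha=\beta g$. Let $s$
be the loop $\{x_*\}\times S^1$, for a base point $x_*\in A$. The next result
does not require $A$ to be aspherical.

\begin{proposition}\label{mt}
The map $g$ induces an isomorphism on cohomology with coefficients in
$\beta^*L$, for every local system $L$ on $M$. The map $\alpha$ induces an
isomorphism $\pi_1(E)/\ncl{s}\cong\pi_1(M)$.
\end{proposition}

\begin{proof}
Over a point $y\in M$, the map $g$ is one of the projections $E_J\to S^1$ of
Lemma \ref{knots}. It is therefore an isomorphism on cohomology with any
constant coefficients. For a map of compact Hausdorff spaces, the stalks of
the higher direct images are the cohomology groups of the fibres. Thus $g$
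induces isomorphisms of sheaves
$R^k\beta_*(\beta^*L)\to R^k\alpha_*(\alpha^*L)$ for all $k$. Comparing the
Leray spectral sequences proves the first claim.

Since $D$ has codimension at least two, $M-D$ is connected and
$\pi_1(M-D)\to\pi_1(M)$ is onto. By Proposition \ref{hyp}(a), $\alpha_*$ is
onto. It clearly kills $s$.

The set $q^{-1}(M-D)$ is path connected and is fixed pointwise by $h$. By
Lemma \ref{knots} and Proposition \ref{hyp}(b), the fundamental group of each
fibre of $\alpha$ is normally generated by a loop which is freely homotopic
to $s$ in $E$. So the regular cover of $E$ with group
$\Gamma=\pi_1(E)/\ncl{s}$ is trivial over each fibre. The fibres are compact
subpolyhedra and $\alpha$ is a closed map. Hence the cover is trivial over
$\alpha^{-1}(U)$ for each $U$ in some open cover of $M$. Its transition
functions are locally constant, and so they are constant on the connected
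fibres. They descend to define a principal $\Gamma$-bundle over $M$ whose
pullback is the given cover. It follows that $\ker\alpha_*\subset\ncl{s}$.
\end{proof}

\section{Reversing the plus-construction}

In this section we prove Theorem \ref{main}. We use Whitehead's gluing
theorem: if two aspherical complexes meet in an aspherical subcomplex whose
fundamental group injects into both, then their union is aspherical and both
groups inject into its fundamental group \cite[Theorem 1B.11]{Ha}.

We first place the group $H$ and the word $w$ in a $4$-ball. That a
$2$-complex embeds in $\R^4$ up to homotopy is classical (cf.\ \cite{Cu}).

\begin{lemma}\label{embed}
Let $\langle y_1,\ldots,y_k\mid r_1,\ldots,r_l\rangle$ be a finite
presentation and $w$ a word in its generators. There is a compact
subpolyhedron $P\subset D^2\times D^2$ meeting the boundary exactly in
$\mu=\{0\}\times\partial D^2$, and a homotopy equivalence from $P$ to the
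presentation complex which takes $\mu$ to the free homotopy class of $w$.
\end{lemma}

\begin{proof}
Put $r_0=w$. Let $\Omega\subset\R^2$ be a disc with $k$ holes, and let
$W=\Omega\times[0,l+1]\times\{0\}\subset\R^4$. Identify $\pi_1(W)$ with the
free group on the generators. For $0\leq i\leq l$, represent $r_i$ by an
embedded polygon in $\Omega\times(i,i+1)\times\{0\}$. Let $e_i$ be the cone on
this polygon from the point $(0,0,i+\frac12,1)$. The $e_i$ are disjoint discs
which meet $W$ only in their boundaries.

Regard $W\cup e_0\cup\cdots\cup e_l$ as a subpolyhedron of $S^4$. Remove from
$S^4$ the interior of a small cube centred at an interior point of a triangle
of $e_0$. What remains of $S^4$ is a PL ball, and $e_0$ meets its boundary in
an unknot. Identify this ball and unknot with $D^2\times D^2$ and $\mu$, and
let $P$ be what remains of the subpolyhedron. The disc $e_0$ has become an
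annulus joining $\mu$ to $w$. Collapsing it leaves
$W\cup e_1\cup\cdots\cup e_l$, which has the homotopy type of the
presentation complex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ be the base and $V$ the fibre of $N$. By a theorem of Myers
\cite{My}, every knot in a closed connected $3$-manifold is homotopic to one
whose exterior is irreducible and has incompressible boundary. Choose such a
knot which is null-homotopic in $Y$. Let $D^2\times S^1$ be a tubular
neighbourhood and $Y_0$ the exterior. By the sphere and loop theorems, $Y_0$
is aspherical and $\pi_1(\partial Y_0)\to\pi_1(Y_0)$ is injective. The
homotopy exact sequences of the bundles show that the preimage $N'\subset N$
of $Y_0$ is aspherical, and that $\pi_1(\partial N')\to\pi_1(N')$ is
injective.

The inclusion $D^2\times S^1\to Y$ extends to a map on $D^2\times D^2$. A
trivialization of the pullback bundle gives a decomposition
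\[
N=N'\cup_{\partial M\times S^1}(M\times S^1),\qquad M=V\times D^2,
\]
in which the circles $\{x\}\times S^1$ are null-homotopic in $N$. Triangulate
$N$ compatibly with this decomposition.

Since $\dim V\geq2$, we can choose a PL disc $D^2\subset V$. Lemma
\ref{embed} then gives a polyhedron $P\subset M$ with $P\cap\partial M=\mu$.
Let $A$ be a second derived neighbourhood of $\partial M\cup P$ in $M$. Then
\begin{equation}\label{A}
A\simeq\partial M\cup_\mu P .
\end{equation}
Apply Proposition \ref{hyp} to $(M,A)$, and form the mapping torus $E$, with
the base point $x_*$ on $\mu$. Define
\[
N_w=N'\cup_{\partial M\times S^1}E,\qquad f_w=\mathrm{id}\cup g .
\]
Let $\iota$ be induced by the inclusions
$P\subset A\subset\widehat M\subset N_w$. Up to conjugacy, $\iota(w)=\mu$.

\emph{Proof of (i).} The loop $s$ is null-homotopic in $N$. Hence the
restriction to $M\times S^1$ of any local system on $N$ is pulled back from
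$M$. The statement about cohomology follows from Proposition \ref{mt}, the
Mayer--Vietoris sequences and the five lemma.

By van Kampen's theorem and Proposition \ref{mt}, both $\pi_1(N_w)/\ncl{s}$
and $\pi_1(N)/\ncl{s}=\pi_1(N)$ are the pushout of
\[
\pi_1(N')\longleftarrow\pi_1(\partial M\times S^1)\longrightarrow\pi_1(M).
\]
The map $f_w$ respects these identifications. So it is surjective on $\pi_1$
with kernel $\ncl{s}$. Van Kampen's theorem also gives
$\pi_1(N)=\pi_1(N')/\ncl{\mu}$. Therefore $s\in\ncl{\mu}$ already in
$\pi_1(N')$, and hence in $\pi_1(N_w)$. Since $\mu$ dies in $\pi_1(N)$, the
kernel is exactly $\ncl{\mu}=\ncl{\iota(w)}$.

\emph{Proof of (ii).} If $w=1$, then $f_w$ is an isomorphism on $\pi_1$ by
(i). Consider the mapping cone of the induced chain map of universal covers.
It is a bounded complex of free $\Z[\pi_1(N)]$-modules whose cohomology
vanishes with all coefficients, so it is contractible. Thus $f_w$ induces a
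homology isomorphism of universal covers, and it is a homotopy equivalence.

\emph{Proof of (iii).} The polyhedron $P$ is aspherical, so $H$ is
torsion-free and $w$ has infinite order. The circle $\mu$ is therefore
injective on $\pi_1$ both in $P$ and in $\partial M=V\times\partial D^2$. By
(\ref{A}) and the gluing theorem, $A$ is aspherical, and both $H$ and
$\pi_1(\partial M)$ inject into $\pi_1(A)$. By Proposition \ref{hyp}(c), the
same statements hold with $\widehat M$ in place of $A$.

The manifold $E$ is a bundle over the circle with fibre $\widehat M$, so it
is aspherical. The homomorphism
\[
\pi_1(\partial E)=\pi_1(\partial M)\times\Z\longrightarrow
\pi_1(\widehat M)\rtimes\Z=\pi_1(E)
\]
is injective. A second use of the gluing theorem shows that $N_w$ is
aspherical and that $\pi_1(E)$ injects into $\pi_1(N_w)$. In particular,
$\iota$ is injective.

\emph{The algorithm.} The triangulated decomposition of $N$, the complex
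$X^m$ with $m=\dim M$, the PL map $\varphi$ and the restriction of $\rho$ near
the vertices are finite data independent of $w$. So is the factor by which
the star of $v$ is shrunk. The polygons and cones in Lemma \ref{embed} can be
written down from $w$ with rational coordinates. The identification of the
ball and unknot in that lemma is known to exist, so it can be found by
searching through subdivisions and simplicial isomorphisms. After this, $N_w$
is obtained by taking derived subdivisions, cones and products, and by gluing
finitely many pieces along explicit PL homeomorphisms. These operations yield
a triangulation effectively. None of them requires knowing whether $w=1$.
\end{proof}

\section{Applications}

Throughout this section $n\geq5$. We write $H_0$ for a group with a finite
aspherical presentation and unsolvable word problem, which exists by
\cite{CM}. An algorithm for aspherical manifolds is required to stop with the
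correct answer only when its input really is aspherical.

\subsection{Recognition of tori and nilmanifolds}

Here we answer the question from the Introduction. A closed manifold of
dimension at least five which is homotopy equivalent to a nilmanifold is
homeomorphic to it. See Hsiang--Wall \cite{HW} for tori and Farrell--Hsiang
\cite{FH} for the general case.

\begin{corollary}\label{torus}
Let $N$ be an $n$-manifold as in Theorem \ref{main} whose fundamental group
has solvable word problem. No algorithm decides whether a closed aspherical
PL $n$-manifold is homotopy equivalent to $N$. If $N$ is the torus $T^n$, or
any $n$-dimensional nilmanifold, no algorithm decides whether such a manifold
is homeomorphic to $N$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $H=H_0$. Every $N_w$ is aspherical. If $w=1$,
then $N_w\simeq N$. If $w\neq1$, then $\pi_1(N_w)$ contains $H_0$, so it has
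unsolvable word problem and is not isomorphic to $\pi_1(N)$. An algorithm as
in the first statement would thus solve the word problem in $H_0$.

A nilmanifold is an iterated principal circle bundle. The projection onto the
third stage of this tower shows that it satisfies the hypothesis of Theorem
\ref{main}. Its fundamental group has solvable word problem. By the rigidity
theorem just quoted, $N_w$ is homeomorphic to $N$ if and only if $w=1$.
\end{proof}

\begin{corollary}\label{curv}
No algorithm decides whether a closed aspherical PL $n$-manifold is
homeomorphic to a flat Riemannian manifold. The same holds for Riemannian
manifolds of nonpositive sectional curvature.
\end{corollary}

\begin{proof}
Take $N=T^n$ and $H=H_0$. If $w=1$, then $N_w$ is homeomorphic to a flat
torus. If $w\neq1$, its group has unsolvable word problem. The group of a
closed nonpositively curved manifold has at most quadratic Dehn function, and
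hence solvable word problem.
\end{proof}

\begin{remark}
In dimensions at most three the torus can be recognized (see \cite{GMW}). Our
proof does not reach dimension four, since Lemma \ref{embed} requires
$\dim M\geq4$. It also gives no information when $N$ is a hyperbolic
manifold.
\end{remark}

\subsection{Markov properties}

The freedom to choose $H$ gives a version of the Adian--Rabin theorem for
closed aspherical manifolds.

\begin{corollary}\label{markov}
Let $\mathcal P$ be a property of finitely presented groups which is
invariant under isomorphism. Suppose that $\pi_1(N)$ has $\mathcal P$ for
some $n$-manifold $N$ as in Theorem \ref{main}. Suppose also that some group
$G$ with a finite aspherical presentation embeds in no group with
$\mathcal P$. Then no algorithm decides whether the fundamental group of a
closed aspherical PL $n$-manifold has $\mathcal P$.
\end{corollary}

\begin{proof}
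Take $H=H_0*G$, and let $w$ be a word in the generators of $H_0$. By parts
(ii) and (iii) of Theorem \ref{main}, $\pi_1(N_w)$ has $\mathcal P$ if and
only if $w=1$.
\end{proof}

Take $N=T^n$. With $G$ free of rank two, the corollary applies to being
abelian, nilpotent, solvable or amenable. With $G=H_0$, it applies to being
residually finite, linear, automatic or CAT(0), since each of these
properties implies that the word problem is solvable.

\subsection{Finite covers}

Finally, we choose $w$ to be nontrivial but invisible in finite quotients.

\begin{corollary}\label{prof}
There are a closed aspherical PL $n$-manifold with nonabelian fundamental
group and a map from it to $T^n$ which induces an isomorphism on the
profinite completions of the fundamental groups. Every connected finite cover
of this manifold has the integral cohomology ring of $T^n$.
\end{corollary}

\begin{proof}
Let $H=\langle a,t\mid ta^2t^{-1}=a^3\rangle$ be the Baumslag--Solitar group,
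and let $w=[tat^{-1},a]$. The presentation is aspherical, being that of an
HNN extension of $\Z$, and $w\neq1$ by Britton's lemma. In a finite quotient
the elements $a^2$ and $a^3$ have the same order, so the order of $a$ is
prime to $6$. Then $a$ is a power of $a^2$, so $tat^{-1}$ is a power of $a$
and $w$ dies.

Apply Theorem \ref{main} with $N=T^n$. By (iii), $N_w$ is aspherical and its
group contains $H$. By (i), every homomorphism from $\pi_1(N_w)$ to a finite
group factors through $\pi_1(N_w)/\ncl{\iota(w)}=\Z^n$. This gives the
isomorphism of profinite completions. It also shows that every connected
finite cover of $N_w$ is the pullback of the cover of $T^n$ defined by a
subgroup $\Lambda\subset\Z^n$ of finite index. Part (i), with coefficients
$\Z[\Z^n/\Lambda]$, shows that the induced map between these covers is an
isomorphism on integral cohomology.
\end{proof}

\begin{thebibliography}{99}

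\bibitem{Ad} S. I. Adian, Algorithmic unsolvability of problems of
recognition of certain properties of groups, \emph{Dokl. Akad. Nauk SSSR} 103
(1955), 533--535.

\bibitem{CL} A. V. Chernavsky and V. P. Leksine, Unrecognizability of
manifolds, \emph{Ann. Pure Appl. Logic} 141 (2006), 325--335.

\bibitem{CM} D. J. Collins and C. F. Miller III, The word problem in groups
of cohomological dimension 2, in \emph{Groups St Andrews 1997 in Bath, I},
London Math. Soc. Lecture Note Ser. 260, 1999, 211--218.

\bibitem{Cu} M. L. Curtis, On 2-complexes in 4-space, in \emph{Topology of
3-manifolds and related topics}, Prentice-Hall, 1962, 204--207.

\bibitem{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups},
Princeton University Press, 2008.

\bibitem{DJ} M. W. Davis and T. Januszkiewicz, Hyperbolization of polyhedra,
\emph{J. Differential Geom.} 34 (1991), 347--388.

\bibitem{DJW} M. W. Davis, T. Januszkiewicz and S. Weinberger, Relative
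hyperbolization and aspherical bordisms, \emph{J. Differential Geom.} 58
(2001), 535--541.

\bibitem{FH} F. T. Farrell and W.-C. Hsiang, Topological characterization of
flat and almost flat Riemannian manifolds $M^n$ ($n\neq3,4$), \emph{Amer. J.
Math.} 105 (1983), 641--672.

\bibitem{FHK} S. Friedl, T. Hirsch and M. Kegel, The unsolvability of the
homeomorphism problem, arXiv:2603.23630.

\bibitem{Gr} M. Gromov, Hyperbolic groups, in \emph{Essays in group theory},
Springer, 1987, 75--263.

\bibitem{GMW} D. Groves, J. F. Manning and H. Wilton, Recognizing geometric
3-manifold groups using the word problem, arXiv:1210.2101.

\bibitem{Ha} A. Hatcher, \emph{Algebraic topology}, Cambridge University
Press, 2002.

\bibitem{HW} W.-C. Hsiang and C. T. C. Wall, On homotopy tori II, \emph{Bull.
London Math. Soc.} 1 (1969), 341--342.

\bibitem{KT} D. M. Kan and W. P. Thurston, Every connected space has the
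homology of a $K(\pi,1)$, \emph{Topology} 15 (1976), 253--258.

\bibitem{Le} I. J. Leary, A metric Kan--Thurston theorem, \emph{J. Topol.} 6
(2013), 251--284.

\bibitem{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces},
Princeton University Press, 1968.

\bibitem{My} R. Myers, Excellent 1-manifolds in compact 3-manifolds,
\emph{Topology Appl.} 49 (1993), 115--127.

\bibitem{NR} G. A. Niblo and L. D. Reeves, The geometry of cube complexes and
the complexity of their fundamental groups, \emph{Topology} 37 (1998),
621--633.

\bibitem{Ra} M. O. Rabin, Recursive unsolvability of group theoretic
problems, \emph{Ann. of Math.} 67 (1958), 172--194.

\bibitem{Sa} M. Sageev, Ends of group pairs and non-positively curved cube
complexes, \emph{Proc. London Math. Soc.} 71 (1995), 585--617.

\bibitem{bal} \emph{Undecidability in two-relator presentations and
four-manifolds}, preprint, arXiv:2612.23192.

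\bibitem{Zi} B. Zimmermann, Zur Klassifikation h\"oherdimensionaler
Seifertscher Faserr\"aume, in \emph{Low-dimensional topology}, London Math.
Soc. Lecture Note Ser. 95, 1985, 214--255.

\end{thebibliography}

\end{document}
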